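# Projective Linking and Positive Holomorphic Chains: A Direct Proof and a Correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming a conjecture on projective hulls, Harvey and Lawson stated that a real analytic $(2p-1)$-cycle in $\mathbf P^n$ bounds a positive holomorphic $p$-chain of mass at most $\Lambda$ exactly when its reduced linking numbers are at least $-\Lambda$. This fails for certain cycles lying on $p$-dimensional algebraic varieties. We prove it for all cycles with no component on such a variety, and for all cycles once a necessary homological condition is added. No conjecture is assumed: we show that every real analytic curve is stable. Slices of high degree replace the induction on $p$ and the Dolbeault–Henkin theorem.

**Table of contents.**

1. Introduction.
2. The Linking Condition.
3. The Projective Hull of a Real Analytic Curve.
4. The Projective Alexander–Wermer Theorem for Curves.
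5. The Theorem in Higher Dimensions.

## 1. Introduction

Let $\Gamma=\sum m_j\Gamma_j$ be a compact oriented real analytic submanifold of dimension $2p-1$ in $\mathbf P^n$, with components $\Gamma_j$ and integer multiplicities $m_j$. We orient the components so that $m_j>0$. For an algebraic subvariety $Z$ of codimension $p$ missing $\Gamma$, Harvey and Lawson [HL₃, HL₄] define the **reduced linking number**

$$\widetilde{\rm Link}(\Gamma,Z)=\frac1{p!}\left(\frac{N\bullet Z}{\deg Z}-\int_N\omega^p\right),$$

where $N$ is any integral chain with $dN=\Gamma$. Call $\Gamma_j$ **algebraic** if it lies in a $p$-dimensional algebraic variety. Let $\Gamma_{\rm alg}$ be the sum of the algebraic components, with their multiplicities.

**Theorem 1.1.** *The following are equivalent.*

*(1) $\Gamma$ bounds a positive holomorphic $p$-chain of mass $\le\Lambda$.*

*(2) (a) $\widetilde{\rm Link}(\Gamma,Z)\ge-\Lambda$ for every $Z$ as above, and (b) $\Gamma_{\rm alg}$ is homologous to zero in some $p$-dimensional algebraic variety $Y$.*

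The main theorem of [HL₄], a projective version of [AW₂], asserts that (1) is equivalent to (2a) alone, provided their Conjecture B holds. **That statement is false as written, so we cannot prove it in that form.** Example 2.4 satisfies (2a) but not (1), for every $p$, and Conjecture B is true by Theorem 1.2 below. Condition (2b) is the exact repair. It is empty when no component is algebraic, and in that case we obtain the conclusion of [HL₄] with the same constant and without the conjecture.

Write $\omega_u=\omega+dd^cu$, and call $u$ **$\omega$-psh** if $\omega_u\ge0$. For compact $K\subset\mathbf P^n$ put

$$\phi_K=\sup\{u:\ u\text{ continuous and }\omega\text{-psh},\ u\le0\text{ on }K\}.$$

Smooth $u$ give the same supremum. The **projective hull** is $\widehat K=\{\phi_K<\infty\}$, and $K$ is **stable** if $\phi_K$ is bounded on $\widehat K$. The hull lies in every algebraic set containing $K$, and it is pluripolar if $K$ is [HL₂, 3.1, 4.2, 4.4].

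**Theorem 1.2.** *Every compact real analytic curve in $\mathbf P^n$ is stable.*

This is Conjecture A of [HL₃], and it contains Conjecture B. It was shown in [HLW] that the hull of such a curve has countable fibres almost everywhere, and that it is analytic off the curve if the curve is stable.

The argument in [HL₄] proceeds by induction over hyperplane slices and invokes the Dolbeault–Henkin theorem [DH]. A second induction then controls the mass. Here one test function gives maximal complexity (§2), and one finiteness argument assembles the chain from curves of high degree (§5). Positivity and the mass bound come out of the construction. Section 3 serves only to remove the conjecture.

Several ingredients are borrowed.

- The duality argument of §4 is that of [HL₃], which draws on [DS]. We add the case of algebraic components.
- Describing a chain by power sums comes from [HL₁] and [DH].
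- Subharmonicity of fibre discriminants, and the use of Hardy spaces to find analytic structure, go back to Oka, Bishop, Wermer and Senichkin (see [AW₁]). A related weighted maximum principle is studied in [ACLR].

As far as we know, the flux argument of §3, the test function of §2 and the use of high degree slices in §5 are new.

We take $d^c=\frac i{2\pi}(\bar\partial-\partial)$ and $\omega=\frac12dd^c\log(1+|x|^2)$. Numbered references to the papers of Harvey and Lawson are to the arXiv versions.

## 2. The Linking Condition

Fix a smooth integral chain $N$ with $dN=\Gamma$, and put $\kappa=p!\,\Lambda-\int_N\omega^p$. Then (2a) says that

$$N\bullet Z\ \ge\ -\kappa\deg Z \tag{2.1}$$

for all positive algebraic cycles $Z$ of codimension $p$ missing $\Gamma$. A positive holomorphic chain $T$ with $dT=\Gamma$ has mass $\le\Lambda$ exactly when $\deg(T-N)\le\kappa$.

Let $B$ be an algebraic subvariety that is smooth along $N$ and transversal to $N$ and $\Gamma$. After a small motion of $Z$ we have $(N\cap B)\bullet Z=N\bullet(B\cap Z)$. Hence

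$$N\cap B\text{ satisfies (2.1) with constant }\kappa\deg B. \tag{2.2}$$

**Lemma 2.1.** *If (2.1) holds, then $\int_N\omega_u^p\ge-\kappa$ for every smooth $\omega$-psh function $u$.*

**Proof.** Suppose first that $\omega_u=\frac1dF^*\omega$, where $F$ is the embedding given by a basis of the forms of degree $d$. By Crofton's formula, $\int_NF^*\omega^p$ is the mean of $N\bullet F^{-1}(H)$ over linear spaces $H$ of codimension $p$. Almost every $F^{-1}(H)$ has degree $d^p$ and misses $\Gamma$, so the inequality holds. By Tian's theorem [T], every Kähler form in the class of $\omega$ is a uniform limit of such forms. Apply this to $(1-\epsilon)u$. ∎

**Proposition 2.2.** *If (2.1) holds, then $\Gamma$ is maximally complex.*

**Proof.** There is nothing to prove for $p=1$. Suppose that the complex tangent space of $\Gamma$ has dimension $\le p-2$ at some point. A generic linear slice of codimension $p-2$ passing near that point is then totally real somewhere. By (2.2) we may assume that $p=2$ and that $\Gamma=\mathbf R^3\times\{0\}$ in local holomorphic coordinates $\zeta_k=\xi_k+i\eta_k$.

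Put $\eta=(\eta_1,\eta_2,\eta_3)$, let $b$ be a cutoff function equal to 1 near $\eta=0$, and set

$$\psi=A\big(\sqrt{1+|\eta|^2}-1\big)+b(\eta)\,(\eta_1\cos\xi_3\pm\eta_2\sin\xi_3).$$

For large $A$ this is plurisubharmonic, has bounded gradient and vanishes on $\Gamma$. The functions $\delta\psi(\zeta/\delta)$ are therefore plurisubharmonic and locally bounded in $C^1$, uniformly in $\delta$. So if $\chi$ is a cutoff function in the chart, $u=\epsilon\chi\,\delta\psi(\zeta/\delta)$ is $\omega$-psh for some $\epsilon>0$ independent of $\delta$.

On $\Gamma$, the form $d^cu$ is a fixed nonzero multiple of $\chi\theta$, where

$$\theta=\cos(\xi_3/\delta)\,d\xi_1\pm\sin(\xi_3/\delta)\,d\xi_2,\qquad \theta\wedge d\theta=\mp\delta^{-1}d\xi_1\wedge d\xi_2\wedge d\xi_3 .$$

By Stokes' theorem,

$$\int_N\omega_u^2=\int_N\omega^2+2\int_\Gamma d^cu\wedge\omega+\int_\Gamma d^cu\wedge dd^cu=\mp c\,\delta^{-1}+O(1)$$

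with $c\neq0$. For one choice of sign this contradicts Lemma 2.1 as $\delta\to0$. ∎

Being real analytic and maximally complex, $\Gamma$ is a real hypersurface in a $p$-dimensional complex submanifold $\Sigma=\bigcup\Sigma_j$. This is its complexification, which we shrink freely. Let $\Sigma_j^+$ be the side of $\Gamma_j$ for which $d[\Sigma_j^+]=-\Gamma_j$ near $\Gamma$. Put

$$R=\sum m_j[\Sigma_j^+].$$

**Proposition 2.3.** *(1) implies (2).*

**Proof.** If $dT=\Gamma$ with $T$ as in (1), then $N\bullet Z=T\bullet Z-\deg(T-N)\deg Z\ge-\kappa\deg Z$. This is (2a).

Near $\Gamma$, the current $T+R$ is closed, positive and locally rectifiable, so it is a holomorphic chain by King's theorem [K]. Hence an irreducible component of $T$ with boundary along $\Gamma_j$ contains one side of $\Sigma_j$. Such a component lies in the Zariski closure $Y$ of $\Gamma_{\rm alg}$ exactly when $\Gamma_j$ is algebraic. The part of $T$ lying in $Y$ thus has boundary $\Gamma_{\rm alg}$. ∎

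A $2p$-chain in $Y$ bounding $\Gamma_{\rm alg}$ amounts to a locally constant integer-valued function on $Y_{\rm reg}-\Gamma_{\rm alg}$ that jumps by $m_j$ across $\Gamma_j$. In particular, (2b) can be checked on each irreducible component of $Y$ separately.

**Example 2.4.** Embed $Y=\big(\mathbf C/(\mathbf Z+i\mathbf Z)\big)\times\mathbf P^{p-1}$ in $\mathbf P^n$. For $p=1$ this can be a plane cubic. Let $t$ be the coordinate on $\mathbf C$ and let $\Gamma=\{\operatorname{Im}t=0\}$. Since $Y-\Gamma$ is connected, (2b) fails, and hence so does (1).

Nevertheless (2a) holds. Put $h=1-\operatorname{Im}t$ for $0<\operatorname{Im}t<1$. Then $dh$ extends to a form on $Y$ that is both $d$-closed and $d^c$-closed. So, with $\Gamma$ oriented as the boundary of the side where $h$ is near 1, Stokes' theorem gives

$$\int_Yh\,dd^cg=\int_\Gamma d^cg$$

for every smooth $(p-1,p-1)$-form $g$.

Given $Z$, average its translates under automorphisms near the identity. This gives a smooth closed positive form $\varphi$ with $\int_N\varphi=N\bullet Z$. Write $\varphi/\deg Z=\omega^p+dd^cg$. Then

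$$p!\,\widetilde{\rm Link}(\Gamma,Z)=\int_\Gamma d^cg=\int_Yh\,dd^cg\ \ge\ -\int_Yh\,\omega^p .$$

**Note 2.5.** For $p=1$ the example is also a counterexample to [HL₃, Theorem 6.1]. The proof there takes the outer edge of $\Sigma$ to lie outside the hull, whereas here the hull is all of $Y$. Also, [HL₄, Lemma 2.9], on which maximal complexity rests in that paper, fails for the curve $z_1z_2=1$, $|z_1|=1$. Neither result is used below.

## 3. The Projective Hull of a Real Analytic Curve

Let $\gamma$ be a compact real analytic curve and put $K=\widehat\gamma$. We may assume $n\ge2$. The complexification $\Sigma$ is a union of annuli whose central circles form $\gamma$. The following statement contains Theorem 1.2.

**Theorem 3.1.** *The function $\phi_\gamma$ is bounded on $K$, and $K$ is compact. If $\Sigma$ is thin enough, then $K\cup\Sigma$ is a locally closed analytic curve, and each component of $\Sigma-\gamma$ either lies in $K$ or misses $K$.*

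Choose an affine chart containing $\overline\Sigma$, with generic linear coordinates $x=(z,w)\in\mathbf C\times\mathbf C^{n-1}$. After thinning $\Sigma$, the projection $\pi(z,w)=z$ is a local biholomorphism on it. Put

$$L=\phi_\gamma+\tfrac12\log(1+|x|^2).$$

This function is lower semicontinuous, bounded on $\gamma$, at least $\log^+|x|$, and finite exactly on $K$. It is the supremum of the plurisubharmonic functions $u+\frac12\log(1+|x|^2)$, with $u$ as in the definition of $\phi_\gamma$. We call these functions *competitors*.

An upper semicontinuous function on an open set of $\mathbf C^m$ is **$q$-psh** if, on each ball in a $(q+1)$-dimensional affine subspace, it is dominated by every pluriharmonic function that dominates it on the boundary. For $q<m$ such functions obey the maximum principle on bounded open sets, and the class is preserved by linear pull-back. We use Słodkowski's theorem [S, Theorem 5.1]: *the sum of a $q$-psh function and an $r$-psh function is $(q+r)$-psh.*

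The function $-L$ is $(n-1)$-psh off $\gamma$. Indeed, let $v$ be pluriharmonic near a closed ball missing $\gamma$, with $v<L$ on the boundary. By compactness, some competitor exceeds $v$ on the boundary. Replacing it inside the ball by its maximum with $v$ gives another competitor. So $v\le L$ in the ball.

For $M>0$ put $g=(M-L)^+$, which vanishes for $|x|\ge e^M$. A *sheet* over a disc $D\subset\mathbf C$ is a holomorphic graph over $D$ contained in $\Sigma$. If $A$ is a finite union of sheets, define

$$S^A_\ell(z)=\sup\Big\{\sum g(x_i):\ \text{at most }\ell\text{ distinct points }x_i\in\pi^{-1}(z)-A\Big\}.$$

**Lemma 3.2.** *If $A$ contains $\gamma\cap\pi^{-1}(D)$, then $S_\ell^A$ is a bounded pointwise limit of subharmonic functions on $D$.*

**Proof.** Let the sheets of $A$ be $w=f_a(z)$. For $k\le\ell$, define on $D\times(\mathbf C^{n-1})^k$

$$\Phi=\sum_i\big(M-L(z,w_i)\big)+\delta\sum_{i<j}\log|w_i-w_j|+\delta\sum_{i,a}\log|w_i-f_a(z)|.$$

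Where no $(z,w_i)$ lies in $A$, this is $k(n-1)$-psh by Słodkowski's theorem. Elsewhere it equals $-\infty$. The space has dimension $k(n-1)+1$, so the maximum principle applies to $\Phi$ minus any harmonic function of $z$.

The logarithmic terms are at most $C\delta\big(1+\sum L(z,w_i)\big)$. So for small $\delta$ we have $\Phi\to-\infty$ as $|w|\to\infty$, and $\sup_w\Phi$ is subharmonic or identically $-\infty$. By the same bound, as $\delta\to0$ it tends to the supremum of $\sum(M-L)$ over $k$ distinct points off $A$. Now take the maximum over $0\le k\le\ell$. ∎

**Proposition 3.3.** *The set $K\cap\pi^{-1}(z)$ is finite for almost every $z$.*

**Proof.** *Step 1: the full fibre sum is bounded.* Write $S_\ell=S_\ell^\emptyset$ and $S=\lim_\ell S_\ell$. There are $r$ and $m$ such that, over every disc of radius $r$, the curve $\gamma$ is covered by a union $A$ of at most $m$ sheets. We have

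$$S^A_\ell\le S_\ell\le S^A_\ell+mM.$$

So the value of $S_\ell$ at the centre exceeds its mean over the disc by at most $mM$.

Choose $c$ with $cr^2/2=mM+1$. Then $S_\ell+c|z|^2$ is everywhere smaller than its mean by at least 1. Its supremum over $|z|\le e^M+r$ is therefore approached in $|z|>e^M$, where $S_\ell=0$. Hence $S\le c(e^M+r)^2$.

It follows that, for every $A$ as in Lemma 3.2, the function $S^A=\lim_\ell S^A_\ell$ satisfies $\Delta S^A\ge0$ as a distribution.

*Step 2: a flux formula.* Take $\beta\in C_0^\infty(\Sigma)$ with $0\le\beta\le1$ and $\beta=1$ near $\gamma$. Choose it so that $\{0<\beta<1\}$ consists of one concentric annulus in each component of $\Sigma-\gamma$. Put $F=S-\pi_*(\beta g)$, where $\pi_*$ sums over the points of $\Sigma$ in a fibre.

Over a small disc, let $A$ be the union of the sheets meeting $\operatorname{supp}\beta$. We may assume $\beta=1$ on those that meet $\gamma$. Index the others by $i$, and write $g_i,\beta_i$ for the restrictions of $g,\beta$ to them. Then

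$$F=S^A+\sum(1-\beta_i)g_i.$$

By Step 1, $\Delta S^A+\sum_{i\in I}\Delta g_i\ge0$ for *every* set $I$ of indices. So the $\Delta g_i$ are measures, and $\Delta S^A\ge\sum(\Delta g_i)^-$. Therefore

$$\nu:=\Delta S^A+\sum(1-\beta_i)\Delta g_i\ \ge\ \sum\min(\beta_i,1-\beta_i)\,|\Delta g_i| . \tag{3.1}$$

By the Leibniz rule, $\nu=\Delta F+\pi_*(2\nabla\beta\cdot\nabla g+g\Delta\beta)$, with derivatives taken in $z$. Thus $\nu$ is a globally defined positive measure, supported in $|z|\le e^M$ when $M$ is large. For smooth $U$ on $\mathbf C$, integration by parts gives

$$\int F\,\Delta U=\int U\,d\nu+\int_\Sigma g\,(2\nabla\beta\cdot\nabla U+U\Delta\beta). \tag{3.2}$$

Taking $U=1$,

$$\|\nu\|=-\int_\Sigma g\,\Delta\beta. \tag{3.3}$$

*Step 3: a dichotomy.* From now on $M\to\infty$, and constants are independent of $M$. By (3.3), $\|\nu\|\le CM$.

Let $\Omega$ be one of the annuli of $\{0<\beta<1\}$. By (3.1), the bounded functions $g/M$ have Laplacians of locally bounded mass on $\Omega$. They are therefore precompact in $W^{1,1}_{\rm loc}(\Omega)$. They increase to the indicator function of $K$. This indicator thus lies in $W^{1,1}_{\rm loc}$, so it is constant almost everywhere.

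If the constant is 0, then $g=0$ almost everywhere on $\Omega$.

If it is 1, a subsequence of $g/M$ tends to 1 in $W^{1,1}$, hence in $L^\infty$, on almost every concentric circle. On such a circle $L\le M$ almost everywhere for some $M$, and then everywhere by semicontinuity. The maximum principle for competitors bounds $L$ between that circle and $\gamma$. So $L$ is locally bounded on $\Omega$.

*Step 4: conclusion.* Replace $\beta$ by a function of the same kind whose annuli are relatively compact in the old ones. On each new annulus $\int\Delta\beta=0$. Moreover, on each of them either $g=0$ almost everywhere, or $g=M-L$ for large $M$. By (3.3), $\|\nu\|$ is now independent of $M$ for large $M$.

Let $\theta\ge0$ be a test function and let $U$ be its logarithmic potential, so that $\Delta U=\theta$. Then $U\le CM$ on $\operatorname{supp}\nu$, and (3.2) gives $\int\theta S\le CM$. But $S/M$ increases to the number of points of $K$ in the fibre. That number is therefore locally integrable. ∎

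**Lemma 3.4.** *Every point of $\mathbf P^n-\gamma$ has a neighbourhood in which $K$ is contained in an analytic curve.*

**Proof.** Choose the coordinates so that the point lies in the chart and its projection is not in $\pi(\gamma)$. By Proposition 3.3 there are a disc $D$ about this projection, with $\overline D\cap\pi(\gamma)=\emptyset$, and an integer $\ell$, such that the fibres of $K$ have at most $\ell$ points over a subset of $\partial D$ of positive length.

Let $w_1$ be one of the fibre coordinates and put $v=(1,w_1,\dots,w_1^\ell)$. The set

$$E=\big\{(\pi(x),\,t\,v(x)):\ \pi(x)\in\partial D,\ |t|\le e^{-(\ell+1)L(x)}\big\}\subset\partial D\times\mathbf C^{\ell+1}$$

is compact. For a row $a(z)$ of $\ell+1$ polynomials, $\log|a\cdot v|-(\ell+1)L$ is $(n-1)$-psh over $\overline D$ and tends to $-\infty$ as $|w|\to\infty$. So for $x_0\in K$ over $z_0\in D$,

$$|a(z_0)\cdot v(x_0)|\le C(x_0)\max_{(z,\xi)\in E}|a(z)\cdot\xi| .$$

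The Hahn–Banach theorem gives a measure $\mu$ on $E$ with $a(z_0)\cdot v(x_0)=\int a(z)\cdot\xi\,d\mu$ for all $a$. By the theorem of F. and M. Riesz, the push-forward of $\xi\mu$ to $\partial D$ has the form

$$\frac{f(z)\,dz}{2\pi i(z-z_0)},\qquad f\in H^1(D,\mathbf C^{\ell+1}),\quad f(z_0)=v(x_0).$$

Disintegrating $\mu$ over $\partial D$ shows that $f(z)$ lies in the span of $v(K\cap\pi^{-1}(z))$ for almost every $z\in\partial D$.

The determinant of any $\ell+1$ of these maps $f$, for varying $x_0$, is of Nevanlinna class and vanishes on a boundary set of positive length. So it vanishes identically. Hence some nowhere zero holomorphic row $a$ on $D$ annihilates all the maps $f$, and $a\cdot v=0$ on $K$ over $D$. Doing this for each fibre coordinate places $K\cap\pi^{-1}(D)$ in an analytic set with finite fibres over $D$. ∎

**Proof of Theorem 3.1.** Lemma 3.4 also holds at points of $\gamma$. To see this, apply it to the boundary $\gamma'$ of a thinner complexification. The maximum principle bounds $\phi_{\gamma'}$ on $\gamma$, so $K\subset\widehat{\gamma'}$.

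Thus near any point $x$, the set $K$ lies in a finite union of analytic discs that meet only at $x$ and are smooth elsewhere. If $x\in\gamma$, we take one of the discs to be a piece of $\Sigma$. Finitely many such neighbourhoods cover $\gamma$. So, after thinning $\Sigma$, the set $K$ lies in $\Sigma$ near every point of $\Sigma-\gamma$.

Let $W$ be a component of $\Sigma-\gamma$, or one of the other discs punctured at $x$. Near each point of $W$ the $(n-1)$-psh function $-L$ equals $-\infty$ off $W$. Hence $-L|_W$ is either identically $-\infty$ or subharmonic.

In the first case $W$ misses $K$. In the second, $L$ is locally integrable on $W$, and so locally bounded by the submean inequality for competitors. The maximum principle then bounds it up to $\gamma$, or up to $x$.

So $\phi_\gamma$ is bounded on $K$ near every point of $\mathbf P^n$, and hence bounded on $K$. Thus $K$ is a sublevel set of $\phi_\gamma$, and is compact. Finally, $K-\gamma$ has no isolated point, by the maximum principle for $-L$. Thinning $\Sigma$ once more gives the remaining assertions. ∎

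## 4. The Projective Alexander–Wermer Theorem for Curves

**Theorem 4.1.** *If $p=1$ and (2) holds, then $\Gamma$ bounds a positive holomorphic 1-chain of mass $\le\Lambda$ supported in $K=\widehat\Gamma$.*

**Proof.** By Lemma 2.1, $\int_\Gamma d^cu\ge-\Lambda$ for all smooth $\omega$-psh $u$. Let $\Lambda_0\in[0,\Lambda]$ be the best constant in this inequality.

For a real $(1,1)$-form $\alpha$ put $q(\alpha)=\inf\{t>0:\alpha\le t\omega\}$. Then $\int_\Gamma d^cu\le\Lambda_0\,q(dd^cu)$ for all smooth $u$. The Hahn–Banach theorem gives a linear functional $Q\le\Lambda_0q$ on $(1,1)$-forms with

$$Q(dd^cu)=\int_\Gamma d^cu. \tag{4.1}$$

Thus $Q$ is a positive current of mass $\le\Lambda_0$, and $\inf Q(\omega_u)=0$, the infimum being over smooth $\omega$-psh $u$.

*The current $Q$ is supported in $K$.* Let $B$ be a closed ball missing $K$, and choose $u$ with $Q(\omega_u)<\epsilon$. Since $\phi_\Gamma=\infty$ on $B$, there are smooth $\omega$-psh functions that are $\le0$ on $\Gamma$ and arbitrarily large on $B$. Halving one and adding a constant gives $v$ with $\omega_v\ge\omega/2$, with $v<u$ on $\Gamma$, and with $v>u$ on $B$.

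A regularized maximum $\tilde u$ of $u$ and $v$ equals $u$ near $\Gamma$ and $v$ near $B$. By (4.1), $Q(\omega_{\tilde u})=Q(\omega_u)<\epsilon$. So $Q$ has mass at most $2\epsilon$ on $B$, and $\epsilon$ is arbitrary.

*The structure of $Q$.* A positive $dd^c$-closed current of bidimension $(1,1)$ supported on an analytic curve is given by a harmonic function on the normalization. We recall why. At a regular point, where the curve is $w=0$, testing against $dd^c(\chi|w|^2)$ kills the transversal coefficients. Weyl's lemma then applies to the remaining one. At a singular point, each branch contributes at worst $a\log(1/|t|)$ with $a\ge0$. The equation $dd^c=0$ forces each $a$, and any point mass, to vanish.

Let $X$ be the normalization of $K\cup\Sigma$. By (4.1), $Q$ is $dd^c$-closed off $\Gamma$, and $Q+R$ is $dd^c$-closed near $\Gamma$. Hence $Q=h[X]$, where $h\ge0$ is harmonic on $X-\Gamma$ and $h+m_j1_{\Sigma_j^+}$ is harmonic near $\Gamma_j$. In particular $dh$ extends to a harmonic form on $X$.

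*The function $h$ is locally constant.* A noncompact component of $X$ contains a component of $\Sigma-\Gamma$ that misses $K$. There $h=0$, so $dh$ vanishes on the whole component of $X$.

A compact component of $X$ normalizes an algebraic curve. By (2b) it carries a function $h_0$, locally constant off $\Gamma$, with the same jumps as $h$. Then $h-h_0$ is harmonic, hence constant.

Since the jumps are integers, the integer part $\lfloor h\rfloor$ has the same jumps as $h$. So $T=\lfloor h\rfloor[X]$ is a positive holomorphic chain with $dT=\Gamma$ and $T\le Q$. ∎

## 5. The Theorem in Higher Dimensions

It remains to prove that (2) implies (1) for $p\ge2$. By Proposition 2.2 we have $\Sigma$ and $R$ at our disposal. Put $P=\overline\Sigma\cup Y$.

**Lemma 5.1.** *There is a linear projection $\pi$ to $\mathbf P^p$ whose centre misses $\widehat P$ and whose restriction to $\Sigma$ has discrete fibres.*

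**Proof.** If $n>p$, then $P$ is pluripolar, and so is $\widehat P$. Project from a point outside $\widehat P$. Pulling back sections of $\mathcal O(d)$ shows that $\widehat P$ maps into the hull of the image of $P$. Repeat until the dimension is $p$.

If some step collapsed a germ of a curve, the current image of $P$ would contain a disc in a line through the current centre. The hull of a disc in a line is the whole line, so this is impossible. ∎

Write $\pi[y:w]=[y]$. The complement of the centre is a vector bundle over $\mathbf P^p$, and we choose $N$ inside it.

For a holomorphic chain $T$ that is finite over its base, let $s_\alpha(T)(y)$ be the sum of the monomial $w^\alpha$ over the fibre at $y$, counted with multiplicities. These **power sums** are sections of $\mathcal O(|\alpha|)$. They are holomorphic wherever $T$ is proper over the base and has no boundary.

Each point of $\mathbf P^p$ has a ball neighbourhood $D$ over which $\Gamma$ lies in an open subset of $\Sigma$ that is a finite branched cover of $D$. Let $R_D$ be the restriction of $R$ to this subset. Over $D$ we have $dR_D=-\Gamma$, so the differences $s_\alpha(R_D)-s_\alpha(R_{D'})$ are holomorphic on overlaps.

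Since $H^1(\mathbf P^p,\mathcal O(k))=0$, there are holomorphic sections $c_\alpha$ on $\mathbf P^p-\pi(\Gamma)$ such that

$$c_\alpha+s_\alpha(R_D)\text{ extends holomorphically to }D,\text{ for every }D. \tag{5.1}$$

For $\alpha=0$ we take $c_0(y)=N\bullet\pi^{-1}(y)+\lfloor\kappa\rfloor$. We seek homogeneous polynomials $a_\alpha(y)$ of degree $|\alpha|$, for $\alpha\ne0$, such that

$$\text{the values }(c_\alpha+a_\alpha)(y)\text{ are the power sums of }c_0(y)\text{ points of }\pi^{-1}(y). \tag{5.2}$$

Let $C\subset\mathbf P^p$ be a smooth curve cut out by a tuple $f$ of $p-1$ forms of degree $d$, and put $B=\pi^{-1}(C)$. Call $C$ **good** if $B$ is transversal to $\Gamma$ and $N$, and $\Gamma\cap B$ satisfies (2b).

**Lemma 5.2.** *For every $d$, almost every $f$ defines a good curve.*

**Proof.** Transversality follows from Sard's theorem. Slicing the chain in (2b) shows that $\Gamma_{\rm alg}\cap B$ bounds in the algebraic curve $Y\cap B$ for almost every $f$. It remains to show that if $\Gamma_j$ is not algebraic, then for almost every $f$ no component of $\Gamma_j\cap B$ is algebraic.

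Consider the pairs $(x,f)$ for which $x\in\Sigma_j$, the map $\pi|_\Sigma$ is unramified at $x$, and $f$ vanishes at $\pi(x)$ with independent differentials. They form a connected complex manifold $I$. Each pair determines a germ of the curve $\Sigma_j\cap B$.

Let $I_e$ be the set of pairs for which, for every $k$, the forms of degree $k$ restrict to a space of dimension $\le ek+1$ on this germ. It is analytic, being defined by minors of Taylor coefficients. Every germ lying in an algebraic curve comes from some $I_e$.

Suppose $I_e=I$. Taking $C$ to be locally a line shows that $\Sigma_j$ is locally the graph of a map that is algebraic on every line. A holomorphic function that is algebraic in each variable separately is algebraic [BM, Ch. IX]. So $\Gamma_j$ would be algebraic.

Hence every $I_e$ has measure zero. By Fubini's theorem, for almost every $f$ no open piece of $\Sigma_j\cap B$ lies in an algebraic curve. ∎

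**Lemma 5.3.** *For each good curve $C$ there are polynomials $a_\alpha$ satisfying (5.2) at all points of $C-\pi(\Gamma)$.*

**Proof.** By (2.2) and Theorem 4.1, $\Gamma\cap B$ bounds a positive holomorphic 1-chain $T_C$ with

$$\deg(T_C-N\cap B)\le\kappa\deg C.$$

It is supported in the hull of $\Gamma\cap B$, which lies in $\overline B\cap\widehat P\subset B$. In $B$, the cycle $T_C-N\cap B$ is homologous to $k$ times the zero section over $C$ for some integer $k$, and the degree bound gives $k\le\kappa$. After adding $\lfloor\kappa\rfloor-k$ copies of that section, $T_C$ has $c_0(y)$ points over $y$.

Over $C\cap D$ the chain $T_C+R_D\cap B$ has no boundary. So by (5.1), $s_\alpha(T_C)-c_\alpha$ extends to a holomorphic section of $\mathcal O(|\alpha|)$ on $C$. Since $C$ is a smooth complete intersection, this section is the restriction of a homogeneous polynomial $a_\alpha$. ∎

**Proposition 5.4.** *There are polynomials $a_\alpha$ satisfying (5.2) at all points of $\mathbf P^p-\pi(\Gamma)$.*

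**Proof.** Good curves meet every component $G$ of this set, so $c_0\ge0$.

A collection of $c$ points of $\mathbf C^{n-p}$ is determined by its power sums of order $\le c$. For $k\ge c$, the map to the power sums of order $\le k$ is proper, so its image is algebraic. Therefore, in an affine chart of the base, (5.2) on $G$ amounts to countably many identities

$$H(a,y)=0\qquad(y\in G).$$

Here each $H$ is holomorphic in $y$ and polynomial in finitely many coefficients of the $a_\alpha$. As $a$ varies, the functions $H(a,\cdot)$ span a finite-dimensional space. So each identity is a finite system of polynomial equations in $a$.

Take finitely many of these identities, for finitely many components $G$. Choose a finite set of points on which evaluation is injective on each of the corresponding spaces. Every nearby set of points has the same property. For large $d$, a nonempty open set of tuples $f$ define curves passing near all these points. By Lemma 5.2, one of these curves is good. The polynomials given by Lemma 5.3 make each chosen $H(a,\cdot)$ vanish along that curve, and hence identically.

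We thus have polynomial equations in countably many unknowns, and every finite subsystem is solvable. The equations generate a proper ideal. The residue field of a maximal ideal containing it has countable dimension over $\mathbf C$, and so equals $\mathbf C$. This gives a common solution. ∎

**Proof of Theorem 1.1.** Take the $a_\alpha$ from Proposition 5.4. On each $D$ the sections

$$c_\alpha+a_\alpha+s_\alpha(R_D)$$

are holomorphic by (5.1). Off $\pi(\Gamma)$ they are the power sums of a positive 0-cycle of constant degree $c_0+s_0(R_D)$. By continuity this holds on all of $D$. By Newton's identities, these 0-cycles are the fibres of a positive holomorphic $p$-chain $W_D$ that is proper and finite over $D$.

Put $T=W_D-R_D$ over $D$. Off the null set $\pi(\Gamma)$, the fibres of $T$ are the positive cycles given by (5.2), and $T$ has no mass over $\pi(\Gamma)$. So these local definitions agree. They define a positive holomorphic chain in $\mathbf P^n-\Gamma$ with $dT=\Gamma$.

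The chain $T$ has $c_0(y)$ points over $y$, so $\deg(T-N)=\lfloor\kappa\rfloor\le\kappa$. Hence its mass is at most $\Lambda$. Together with Proposition 2.3 and Theorem 4.1, this proves the theorem. ∎

## References

[ACLR] J. T. Anderson, J. A. Cima, N. Levenberg and T. J. Ransford, *Projective hulls and characterizations of meromorphic functions*, arXiv:1107.4345.

[AW₁] H. Alexander and J. Wermer, *Several Complex Variables and Banach Algebras*, 3rd ed., Springer, 1998.

[AW₂] H. Alexander and J. Wermer, *Linking numbers and boundaries of varieties*, Ann. of Math. **151** (2000), 125–150.

[BM] S. Bochner and W. T. Martin, *Several Complex Variables*, Princeton University Press, 1948.

[DH] P. Dolbeault and G. Henkin, *Chaînes holomorphes de bord donné dans $\mathbf{CP}^n$*, Bull. Soc. Math. France **125** (1997), 383–445.

[DS] J. Duval and N. Sibony, *Polynomial convexity, rational convexity, and currents*, Duke Math. J. **79** (1995), 487–513.

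[HL₁] F. R. Harvey and H. B. Lawson, Jr., *On boundaries of complex analytic varieties, I*, Ann. of Math. **102** (1975), 223–290.

[HL₂] F. R. Harvey and H. B. Lawson, Jr., *Projective hulls and the projective Gelfand transform*, Asian J. Math. **10** (2006); arXiv:math/0510286.

[HL₃] F. R. Harvey and H. B. Lawson, Jr., *Projective linking and boundaries of positive holomorphic chains in projective manifolds, Part I*, arXiv:math/0512379.

[HL₄] F. R. Harvey and H. B. Lawson, Jr., *Projective linking and boundaries of positive holomorphic chains in projective manifolds, Part II*, arXiv:math/0608029.

[HLW] F. R. Harvey, H. B. Lawson, Jr. and J. Wermer, *The projective hull of certain curves in $\mathbf C^2$*, arXiv:math/0611482.

[K] J. King, *The currents defined by analytic varieties*, Acta Math. **127** (1971), 185–220.

[S] Z. Słodkowski, *The Bremermann–Dirichlet problem for $q$-plurisubharmonic functions*, Ann. Scuola Norm. Sup. Pisa (4) **11** (1984), 303–326.

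[T] G. Tian, *On a set of polarized Kähler metrics on algebraic manifolds*, J. Differential Geom. **32** (1990), 99–130.
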